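\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title[Conical degeneracies of the first two bands]{Uniqueness and
non-degeneracy of conical points between the first two bands of planar
periodic operators}
\author{Claude}
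\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine how the first two Bloch bands of a real periodic elliptic
  operator in the plane can touch without overlapping. No symmetry,
  smallness or genericity is assumed. Either there are exactly two
  touching points, both non-degenerate cones, or all touching points are
  half-periods, and there the bands separate linearly in every direction
  but one. Quadratic touchings, triple points and additional pairs of
  cones never occur. Hence Dirac points can merge only at half-periods,
  and in an inversion-symmetric medium four eigenvalue computations
  decide whether the bands touch. The proof follows the Morse index along
  a family of Moutard transformations.
\end{abstract}

\maketitle

\section{Introduction}

The rule of von Neumann and Wigner \cite{vNW} describes the eigenvalue
crossings of a typical parametric family. It is silent about a family
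that is given to us: there may be any number of degeneracies, and they
need not be cones. Both issues matter in computations. The iteration of
Berkolaiko and Parulekar \cite{BP} is proved to converge quadratically
under the hypothesis that its target is a non-degenerate conical point,
and a search cannot be stopped until one knows how many points there are
to find. We take up these questions in their principal application, the
band structure of two-dimensional crystals.

\begin{problem}
  Given a periodic medium in the plane whose first two bands touch
  without overlapping, find the number, the location and the shape of
  the touching points.
\end{problem}

A model example is the matrix family
\begin{equation}
  \label{eq:model}
  \begin{pmatrix} 0 & h(k)\\ \overline{h(k)} & 0 \end{pmatrix},
  \qquad h(k) = 1+\tfrac12 e^{ik_1} + p\,e^{ik_2},
\end{equation}
see \cite{Mon} and \cite[Sec.~5.4]{BP}. For $\frac12<p<\frac32$ its
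eigenvalues $\pm|h|$ meet at two conical (``Dirac'') points $\pm k_*$. At
$p=\frac12$ these merge at $(\pi,\pi)$, where the eigenvalues separate
linearly in all directions but one. For $0<p<\frac12$ there is a gap. The
same sequence of events has been observed in an optical lattice
\cite{Tar}. Other matrix families behave quite differently
(Section~\ref{sec:nonplanar}). We will show that for differential
operators in the plane these two kinds of touching are the only ones.

Let $\Gamma\subset\R^2$ be any lattice and let
\begin{equation}
  \label{eq:H}
  H = \frac1w\big({-\dv A\nabla} + V\big)
\end{equation}
have real $\Gamma$-periodic coefficients. The matrix $A$ is symmetric,
positive definite and Lipschitz, the functions $V$ and $w$ are bounded and
measurable, and $\inf w>0$. This class contains all Schr\"odinger
operators with bounded periodic potentials. Denote by
$\lambda_1(k)\le\lambda_2(k)\le\cdots$ the Bloch eigenvalues of $H$. The
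quasimomentum $k$ is taken modulo the dual lattice. The four points with
$k=-k$ are called \emph{half-periods}.

\begin{theorem}
  \label{thm:main}
  Suppose that $\lambda_1(k_*)=\lambda_2(k_*)=E$ and that $\lambda_2\ge E$
  in a neighborhood of $k_*$. Then the multiplicity of $E$ at $k_*$ is
  exactly two, and the following holds.
  \begin{enumerate}
  \item[(a)] If $k_*$ is not a half-period, it is a non-degenerate conical
    point:
    \begin{equation}
      \label{eq:cone}
      \lambda_{1,2}(k_*+\kappa)
      = E + \tau\cdot\kappa \mp \sqrt{G\kappa\cdot\kappa} + O(|\kappa|^2),
    \end{equation}
    where $\tau\in\R^2$ and $G\kappa\cdot\kappa>(\tau\cdot\kappa)^2$ for
    all $\kappa\neq0$. Moreover, $\lambda_1(k)<E$ for every
    $k\neq\pm k_*$.
  \item[(b)] If $k_*$ is a half-period, there is a vector $j\neq0$ such
    that
    \begin{equation}
      \label{eq:semi}
      \lambda_{1,2}(k_*+\kappa) = E \mp |j\cdot\kappa| + O(|\kappa|^2).
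    \end{equation}
  \end{enumerate}
\end{theorem}

We call a cone with $G\kappa\cdot\kappa>(\tau\cdot\kappa)^2$ for
$\kappa\ne0$ \emph{upright}. By the theorem, the first two bands of
\emph{any} operator \eqref{eq:H} meet in at most one pair of upright
cones. If the bands do not overlap, every touching point satisfies the
hypothesis, and we obtain the following answer to the Problem.

\begin{corollary}
  \label{cor:main}
  Suppose that $\max\lambda_1\le\min\lambda_2$. If the set
  $\{k:\lambda_1(k)=\lambda_2(k)\}$ is not empty, it is either one pair
  $\pm k_*$ of non-degenerate conical points, which are the only maximizers
  of $\lambda_1$, or it consists of half-periods of type \eqref{eq:semi}.

  Suppose in addition that the coefficients are even and that $\lambda_1$
  is simple at the four half-periods. Then the bands touch if and only if
  the product of the parities of the four corresponding eigenfunctions is
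  $-1$.
\end{corollary}

Section~\ref{sec:discussion} explains the geometry behind the proof and
reviews earlier work. Section~\ref{sec:tools} introduces two deformations
of the operator, which are used in Section~\ref{sec:proofs} to prove the
theorem and the corollary. The examples of Section~\ref{sec:examples}
illustrate the results and show that the hypotheses are needed.

\subsection{Notation}

The sign $\int$ denotes the mean value over $\TT=\R^2/\Gamma$, and the dot
product is bilinear. We write $R$ for the rotation by $\pi/2$ and
$[a,b]=R\nabla a\cdot\nabla b$ for the Jacobian of two functions. The space
$H_k$ consists of all $v\in H^1_{\rm loc}(\R^2)$ with
$v(x+\gamma)=e^{ik\cdot\gamma}v(x)$ for $\gamma\in\Gamma$.

An operator $L=-\dv A\nabla+q$ is \emph{admissible} if its coefficients
are real and periodic, $A\in W^{1,4}(\TT)$ is symmetric and positive
definite, and $q\in L^4(\TT)$. Its form on $H_k$ is
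\[
  Q(v,h)=\int A\nabla v\cdot\nabla\bar h+qv\bar h,\qquad Q(v)=Q(v,v).
\]
We let $\ind(L,k)$ be the largest dimension of a subspace of $H_k$ on which
$Q$ is negative definite. For $q=V-Ew$ this is the number of eigenvalues
$\lambda_n(k)$ below $E$.

A \emph{solution} means a weak solution of $Lv=0$ on $\R^2$. Solutions
belong to $W^{2,4}_{\rm loc}\subset C^1$ \cite[Ch.~8--9]{GT}, and a solution
which vanishes on an open set is zero \cite{Ale}. We will also use that the
index is constant along a continuous path of admissible forms whose kernels
have constant dimension.

\section{Discussion}
\label{sec:discussion}

\subsection{Geometric interpretation}

At a point where the bands touch without overlapping, the eigenspace
usually contains a complex Bloch wave $u=f+ig$ which carries no net
current. In two dimensions the current of such a wave has a periodic stream
function $s$, defined up to an additive constant. Each choice of $s$
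without zeros produces a new periodic operator. For $L=-\Delta+q$ it is
equivalent to
\begin{equation}
  \label{eq:classical}
  -\Delta+q-2\Delta\log|s|.
\end{equation}
At all quasimomenta other than those of $u$ and $\bar u$, the new operator
has the same index as $L$. When the constant is moved so that $s$ almost
vanishes somewhere, \eqref{eq:classical} develops a narrow well with a
bound state. Such a state does not feel the quasimomentum. So the index is
positive everywhere else, which gives uniqueness.

To find the shape of the touching we make the medium stiffer along the
curves on which $u$ has constant phase. This preserves $u$ and raises
everything else, and so turns weak inequalities into strict ones. At a
half-period one more idea is needed. Wells can be created both at the
minimum and at the maximum of $s$, and the two choices would force opposite
winding numbers on a quadratic touching.

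\subsection{Relation to earlier work}

Conical points of continuum operators have been established for weak
potentials by Colin de Verdi\`ere \cite{CdV} and Grushin \cite{Gru}.
Fefferman and Weinstein \cite{FW} treated honeycomb potentials for all
coupling constants outside an exceptional set, and Berkolaiko and Comech
\cite{BC} clarified the role of symmetry. The limits of strong binding and
of high contrast are studied in \cite{FLW} and \cite{HLL}. Each of these
works starts from a symmetry or from a small parameter.

For general planar operators, Filonov and Kachkovskiy \cite{FK} proved that
the global extrema of band functions are isolated. This implies that
non-overlapping bands touch at finitely many points, but gives neither
their number nor their shape. Tao and Yang \cite{TY} have recently shown
that the edges of open gaps are non-degenerate for generic potentials. The
closest analogue of our result that we know is discrete. The spectral curve
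of a planar bipartite dimer model is a Harnack curve, and so meets the unit
torus in at most two points \cite{KOS}. That proof relies on the bipartite
structure and on Kasteleyn signs.

The operator \eqref{eq:classical} is the classical double Moutard
transformation, used in spectral theory by Taimanov and Tsarev \cite{TT}.
In a related setting, Grinevich and Taimanov \cite{GrT} observed that such
transformations preserve Floquet multipliers while changing double points.
We use the transformation to compute a Morse index. The fact that a
negative parity product forces a degeneracy is well known \cite{FuK,KWKR}.
What is new in the parity test of Corollary~\ref{cor:main} is the converse.

\subsection{Locating the conical point}

By \eqref{eq:cone}, the function $(\lambda_2-\lambda_1)^2$ has a
non-degenerate minimum at $k_*$, which is the hypothesis imposed in
\cite{BP}. Part (a) also bounds $E-\lambda_1(k)$ from below by a multiple
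of the distance from $k$ to $\pm k_*$. The maximizer of $\lambda_1$ on a
grid of step $\epsilon$ is therefore within $O(\epsilon)$ of the conical
point, and can serve as a starting value for a local iteration. Once one
upright cone has been found, no exhaustive search such as that of \cite{DP}
is needed to exclude others.

We do not count cones which are not upright; these force the bands to
overlap. In case (b) we do not determine the order of contact in the
direction $j^\perp$, nor whether two half-periods can be touching points at
once.

\section{Stationary waves}
\label{sec:tools}

\subsection{Perturbation of the quasimomentum}

For $v,h\in H_k$ and $\kappa\in\R^2$ we have
\begin{equation}
  \label{eq:shift}
  Q(e^{i\kappa\cdot x}v,e^{i\kappa\cdot x}h)
  =Q(v,h)+J_\kappa(v,h)+\int (A\kappa\cdot\kappa)\,v\bar h,
\end{equation}
where $J_\kappa(v,h)=i\int A\kappa\cdot(v\nabla\bar h-\bar h\nabla v)$ is a
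Hermitian form, linear in $\kappa$. Suppose that $\ind(L,k)=0$ and let
$\cE$ be the kernel of $Q$ on $H_k$. For $\varphi\in\cE$,
\begin{gather}
  \label{eq:second}
  Q\big(e^{it\xi\cdot x}(\varphi+tv)\big)
  =tJ_\xi(\varphi,\varphi)+t^2b_\xi(\varphi;v)+O(t^3),\\
  \notag
  b_\xi(\varphi;v):=Q(v)+2\Real J_\xi(\varphi,v)
  +\int(A\xi\cdot\xi)|\varphi|^2 .
\end{gather}
If $J_\xi$ vanishes on $\cE$, then $b_\xi(\varphi;\cdot)$ attains its
minimum $B_\xi(\varphi)$ on $H_k$. A minimizer $v$ is called a
\emph{corrector}. It can be chosen to depend linearly on $\varphi$, and it
is characterized by the condition that
\begin{equation}
  \label{eq:corrector}
  z=i(\xi\cdot x)\varphi+v \quad\text{is a solution.}
\end{equation}
The Hermitian form $B_\xi$ on $\cE$ is that of second order perturbation
theory \cite{Kato}. Thus, for small $t\ne0$,
\begin{equation}
  \label{eq:Bindex}
  \ind(L,k+t\xi)=
  \begin{cases}
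    0 & \text{if $B_\xi$ is positive definite},\\
    \dim\cE & \text{if $B_\xi$ is negative definite}.
  \end{cases}
\end{equation}

\begin{definition}
  A solution $u=f+ig\in H_k$ is a \emph{stationary wave} if its real and
  imaginary parts $f$, $g$ are linearly independent and
  $\int A(f\nabla g-g\nabla f)=0$.
\end{definition}

The second condition says that $J_\kappa(u,u)=0$ for all $\kappa$. The first
is automatic if $u\neq0$ and $k$ is not a half-period.

For two solutions $a,b$ the vector field
\[
  \omega(a,b)=RA(a\nabla b-b\nabla a)
\]
is a gradient, because $A(a\nabla b-b\nabla a)$ is divergence free. For a
stationary wave, $\omega(f,g)$ is periodic with zero mean. Hence
$\omega(f,g)=\nabla\psi$, where $\psi$ is periodic and $\int\psi=0$. The
function $\psi$ is not constant. Otherwise $u$ would have constant phase on
some disc, and $f,g$ would be dependent by unique continuation.

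\subsection{The Moutard transformation}

Fix a stationary wave $u\in H_k$ and put $\delta=\det A$. For $c$ in
\[
  \cC=(-\infty,-\max\psi)\cup(-\min\psi,\infty)
\]
the function $s=\psi+c$ has no zeros, and we define the admissible operator
\begin{equation}
  \label{eq:Lc}
  L_c=-\dv\big(s^{-2}A\nabla\big)
  +s^{-2}\Big(q+\frac{2\delta[f,g]}{s}\Big),
\end{equation}
with form $Q_c$. Since $c^2Q_c\to Q$ as $|c|\to\infty$, we regard
$\cC\cup\{\infty\}$ as a connected arc, with $L$ at the point $\infty$.

\begin{lemma}
  \label{lem:moutard}
  Let $v$ be a solution for $L$, and let $\nabla\alpha=\omega(f,v)$,
  $\nabla\beta=\omega(g,v)$. Then the \emph{transform}
  \begin{equation}
    \label{eq:W}
    W=sv-g\alpha+f\beta
  \end{equation}
  is a solution for $L_c$. The wave $u$ is stationary for $L_c$. With
  respect to $L_c$, the roles of $s,\alpha,\beta$ for the solution $W$ are
  played by $-1/s$, $\alpha/s$, $\beta/s$. Repeating the construction with
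  these three functions takes $L_c$ back to $L$ and $W$ to $-v$.
\end{lemma}

\begin{proof}
  From the definition of $\omega$ we get
  $v\nabla s-g\nabla\alpha+f\nabla\beta=0$, so that
  \begin{equation}
    \label{eq:jet}
    (W,\nabla W)=s\,(v,\nabla v)-\alpha\,(g,\nabla g)+\beta\,(f,\nabla f).
  \end{equation}
  Let $d(v)=f[g,v]+g[v,f]+v[f,g]$ be the determinant with rows
  $(f,\nabla f)$, $(g,\nabla g)$, $(v,\nabla v)$. By \eqref{eq:jet},
  $d(W)=s\,d(v)$. The identity $ARA=\delta R$ gives, for any function $h$,
  \begin{equation}
    \label{eq:cyclic}
    A\,\omega(f,g)\cdot\nabla h=\delta\big(d(h)-h[f,g]\big).
  \end{equation}
  Take $h=v$ and sum over the cyclic permutations of $f,g,v$. Together with
  \eqref{eq:jet} this yields
  \[
    -LW=A\nabla s\cdot\nabla v-A\nabla\alpha\cdot\nabla g
    +A\nabla\beta\cdot\nabla f=2\delta\,d(v).
  \]
  By \eqref{eq:cyclic} with $h=W$, the right side equals
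  $2s^{-1}\big(A\nabla s\cdot\nabla W+\delta[f,g]W\big)$. This is the
  equation $L_cW=0$.

  Taking $v=0$ and constant $\alpha,\beta$ shows that $L_cf=L_cg=0$. For
  $L_c$ the field $\omega$ is replaced by $s^{-2}\omega$, and by
  \eqref{eq:jet}
  \[
    s^{-2}\omega(f,g)=\nabla(-1/s),\quad
    s^{-2}\omega(f,W)=\nabla(\alpha/s),\quad
    s^{-2}\omega(g,W)=\nabla(\beta/s).
  \]
  The last claim follows by substitution into \eqref{eq:Lc} and
  \eqref{eq:W}.
\end{proof}

\begin{lemma}
  \label{lem:index}
  \begin{enumerate}
  \item[(i)] If $k'\ne\pm k$, then $\ind(L_c,k')=\ind(L,k')$ for all
    $c\in\cC$.
  \item[(ii)] If $c\in\cC$ is close enough to $-\min\psi$ or to
    $-\max\psi$, then $\ind(L_c,k')\ge1$ for every $k'$.
  \end{enumerate}
  Consequently, $\ind(L,k')\ge1$ for all $k'\neq\pm k$.
\end{lemma}

\begin{proof}
  (i) Let $v\in H_{k'}$ be a solution. The fields $\omega(u,v)$ and
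  $\omega(\bar u,v)$ have the non-zero quasimomenta $k'+k$ and $k'-k$. So
  they have unique primitives $\alpha+i\beta\in H_{k'+k}$ and
  $\alpha-i\beta\in H_{k'-k}$. Then
  \[
    W=sv-\tfrac i2\big((\alpha+i\beta)\bar u-(\alpha-i\beta)u\big)
    \in H_{k'} .
  \]
  The functions $(\alpha\pm i\beta)/s$ also lie in $H_{k'\pm k}$. By
  Lemma~\ref{lem:moutard}, the linear map $v\mapsto W$ is injective, and the
  same holds with $L$ and $L_c$ exchanged. Thus the dimension of the kernel
  on $H_{k'}$ is constant along $\cC\cup\{\infty\}$, and so is the index.

  (ii) Replacing $g$ by $-g$ if necessary, we may assume
  $c\downarrow-\min\psi$, so that $s>0$. Put $y=s^{-2}$. Since
  $\delta^{-1}A\nabla s=R(f\nabla g-g\nabla f)$, we have
  $2[f,g]=-\dv(\delta^{-1}A\nabla s)$. Integration by parts gives, for the
  periodic function $1/s$,
  \[
    Q_c(1/s)=-\int A\nabla y\cdot\nabla y+\int qy^2
    -\frac12\int y\,A\nabla y\cdot\nabla\log\delta .
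  \]
  Choose a smooth partition $\sum\chi_l^2=1$, with each $\chi_l$ supported
  in a disc embedded in $\TT$. Then
  \begin{equation}
    \label{eq:ims}
    \sum_l Q_c(\chi_l/s)
    =Q_c(1/s)+\sum_l\int y^2A\nabla\chi_l\cdot\nabla\chi_l
    \le -C_1\|\nabla y\|_2^2+C_2\|y\|_2^2 ,
  \end{equation}
  with $C_1,C_2>0$ independent of $c$. Here we used that $q$ and
  $\nabla\log\delta$ are in $L^4$, and that
  $\|y\|_4\le\epsilon\|\nabla y\|_2+C_\epsilon\|y\|_2$.

  We claim that $\|\nabla y\|_2/\|y\|_2\to\infty$. As $\psi$ is Lipschitz,
  $\|y\|_2\to\infty$. If the ratio were bounded along a sequence, a
  subsequence of $y/\|y\|_2$ would converge in $L^2$ to a non-zero function
  in $H^1(\TT)$. This function is constant on $Z=\{\psi=\min\psi\}$ and
  vanishes outside $Z$. That forces $Z=\TT$, whereas $\psi$ is not constant.

  So \eqref{eq:ims} is eventually negative, and $Q_c(\chi_l/s)<0$ for some
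  $l$. A function supported in an embedded disc extends to an element of
  any $H_{k'}$ with the same value of $Q_c$.
\end{proof}

\subsection{Stiffening the medium}

\begin{lemma}
  \label{lem:stiff}
  Let $\ind(L,k)=0$, let $u\in H_k$ be a stationary wave, and put
  $\cE_0=\spn(u,\bar u)\cap H_k$. There are admissible operators $L^\sigma$,
  $\sigma\ge0$, with $L^0=L$ and $Q^\sigma\ge Q$ on every $H_{k'}$, such
  that the following holds for $\sigma>0$.
  \begin{enumerate}
  \item[(i)] The wave $u$ is stationary for $L^\sigma$. The kernel of
    $Q^\sigma$ on $H_k$ is $\cE_0$, and all forms $J^\sigma_\xi$ vanish on
    it.
  \item[(ii)] If $0\ne\varphi\in\cE_0$, $\xi\neq0$, and $v$ is a corrector
    for $L^\sigma$, then $b^{\sigma'}_\xi(\varphi;v)<B^\sigma_\xi(\varphi)$
    for $0\le\sigma'<\sigma$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose a small disc on which $\nabla\psi\neq0$. There
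  $u=\rho e^{i\theta}$ with $\rho>0$, and $\nabla\psi=\rho^2RA\nabla\theta$,
  so that $(\theta,\psi)$ are local $C^1$ coordinates. Let $\eta\ge0$,
  $\eta\not\equiv0$, be smooth and supported in the disc. Put
  \[
    X=R\nabla\theta,\qquad \mu=X\cdot\nabla\log\rho,\qquad
    Yv=X\cdot\nabla v-\mu v=\rho\,X\cdot\nabla(v/\rho).
  \]
  We extend $\eta$, $X$ and $\mu$ periodically and define
  $Q^\sigma(v)=Q(v)+\sigma\int\eta|Yv|^2$. The coefficients of this form are
  $A+\sigma\eta XX^T$ and $q+\sigma\big(\eta\mu^2+\dv(\eta\mu X)\big)$.
  They are admissible, since $X$ and $\mu$ are in $W^{1,4}$. Note that
  $Yu=Y\bar u=0$.

  Conversely, we claim that
  \begin{equation}
    \label{eq:rigid}
    Lz=0 \ \text{ and } \ \eta\,Yz=0
    \quad\Longrightarrow\quad z\in\spn(u,\bar u).
  \end{equation}
  Indeed, on a small coordinate rectangle we have $z=\rho F(\theta)$, and so
  $\omega(u,z)=e^{i\theta}(F'-iF)\nabla\psi$. This field is a gradient. Its
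  primitive depends only on $\psi$, while $e^{i\theta}(F'-iF)$ depends only
  on $\theta$. The latter is therefore constant, and $F$ is a combination of
  $e^{\pm i\theta}$. Unique continuation proves \eqref{eq:rigid}.

  Since $Q\ge0$ on $H_k$, \eqref{eq:rigid} identifies the kernel of
  $Q^\sigma$. The field $\omega(f,g)$ does not depend on $\sigma$, because
  $X\cdot\nabla\theta=0$. If $k$ is not a half-period then $\cE_0=\C u$.
  Otherwise $\cE_0=\spn(f,g)$, and the only entry of $J^\sigma_\xi$ that
  could be non-zero is $i\xi\cdot\int A(f\nabla g-g\nabla f)$. In both cases
  (i) follows.

  For (ii), let $z$ be as in \eqref{eq:corrector}. Then
  $Yz=i(\xi\cdot X)\varphi+Yv$, and \eqref{eq:second} gives
  \[
    b^{\sigma'}_\xi(\varphi;v)
    =B^\sigma_\xi(\varphi)-(\sigma-\sigma')\int\eta|Yz|^2 .
  \]
  If the integral vanished, we would have $Lz=L^\sigma z=0$, and $z$ would
  be bounded by \eqref{eq:rigid}. But $z$ grows linearly.
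\end{proof}

\section{Proof of the main result}
\label{sec:proofs}

We apply the preceding section with $q=V-Ew$ and $k=k_*$. The hypotheses of
Theorem~\ref{thm:main} then read
\begin{equation}
  \label{eq:hyp}
  \ind(L,k)=0,\qquad \dim\cE\ge2,\qquad
  \ind(L,k')\le1\ \text{ for $k'$ near $k$}.
\end{equation}
The theorem will be deduced from Lemmas~\ref{lem:generic} and
\ref{lem:half} below, together with two facts about Hermitian forms $P_1$,
$P_2$ on a finite-dimensional space. If no real combination of them is
definite, they have a common non-zero null vector $u$, that is,
$P_1(u)=P_2(u)=0$. If $P_1(u)<0$ whenever $u\neq0$ and $P_2(u)=0$, then
$P_1+rP_2$ is negative definite for some $r\in\R$ (Finsler's lemma). Both
follow from the Toeplitz--Hausdorff theorem \cite[Ch.~1]{HJ}, by which the
image of the unit sphere under $(P_1,P_2)$ is convex.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
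  (a) By \eqref{eq:shift} and \eqref{eq:hyp}, each $J_\xi$ has at most one
  negative direction on $\cE$. Since $J_{-\xi}=-J_\xi$, it also has at most
  one positive direction. We show that $J_\xi$ is non-singular on $\cE$ for
  every $\xi\neq0$. Let $\xi,\zeta$ be a basis of $\R^2$.

  Suppose first that $J_\xi=0$ on $\cE$. Every $\varphi\neq0$ in $\cE$ with
  $J_\zeta(\varphi,\varphi)=0$ is then a stationary wave, and
  $B_\xi(\varphi)<0$ by Lemma~\ref{lem:generic}. Hence $B_\xi+rJ_\zeta$ is
  negative definite for some $r$. Put $\kappa=t\xi+rt^2\zeta$ and let
  $v(\varphi)$ be the corrector. By \eqref{eq:shift},
  \[
    Q\big(e^{i\kappa\cdot x}(\varphi+tv(\varphi))\big)
    =t^2\big(B_\xi(\varphi)+rJ_\zeta(\varphi,\varphi)\big)+O(t^3).
  \]
  So $\ind(L,k+\kappa)\ge2$ for small $t\ne0$, contradicting
  \eqref{eq:hyp}.

  Suppose next that $J_\xi$ is non-zero on $\cE$ but has a vector
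  $\varphi\ne0$ in its kernel. After changing the sign of $\xi$ if
  necessary, there is $e\in\cE$ with $J_\xi(e,e)=-1$. If
  $J_\zeta(\varphi,\varphi)\neq0$, then $J_{\xi+r\zeta}$ is negative definite
  on $\spn(e,\varphi)$ for small $r$ of a suitable sign, which is
  impossible. So $\varphi$ is stationary, and Lemma~\ref{lem:generic} gives
  $v$ with $b_\xi(\varphi;v)<0$. On the functions $e^{it\xi\cdot x}e$ and
  $e^{it\xi\cdot x}(\varphi+tv)$ the form $Q$ has the matrix
  \[
    \begin{pmatrix}
      -t+O(t^2) & O(t^2)\\ O(t^2) & t^2b_\xi(\varphi;v)+O(t^3)
    \end{pmatrix}.
  \]
  It is negative definite for small $t>0$, again contradicting
  \eqref{eq:hyp}.

  We conclude that $\dim\cE=2$ and that $J_\xi$ has signature $(1,1)$ for
  all $\xi\neq0$. Up to $O(|\kappa|^2)$, the numbers
  $\lambda_{1,2}(k+\kappa)-E$ are the eigenvalues of $J_\kappa$ in a basis of
  $\cE$ that is orthonormal with the weight $w$. This is \eqref{eq:cone}.
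  As no $J_\xi$ is definite, $\cE$ contains a stationary wave. By
  Lemma~\ref{lem:index}, $\lambda_1(k')<E$ for all $k'\ne\pm k$.

  (b) Now $\cE$ has a basis of real functions. On real elements of $\cE$
  consider the alternating bilinear map
  $S(f,g)=\int A(f\nabla g-g\nabla f)\in\R^2$. By Lemma~\ref{lem:half} and
  \eqref{eq:hyp}, $S(f,g)\ne0$ whenever $f$ and $g$ are independent. This
  rules out $\dim\cE\ge3$: a linear map $\Lambda^2\R^3\to\R^2$ has a kernel,
  and every element of $\Lambda^2\R^3$ has the form $f\wedge g$. So
  $\dim\cE=2$. In a real orthonormal basis $f,g$, the matrix of $J_\kappa$
  has zero diagonal and off-diagonal entries $\pm i\,j\cdot\kappa$, where
  $j=S(f,g)\ne0$. This gives \eqref{eq:semi}.
\end{proof}

It remains to establish the two lemmas.

\begin{lemma}
  \label{lem:generic}
  Suppose that $k$ is not a half-period, $\ind(L,k)=0$, and $u\in H_k$ is a
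  stationary wave. Then for every $\xi\ne0$ there is $v\in H_k$ with
  $b_\xi(u;v)<0$.
\end{lemma}

\begin{proof}
  The kernel of the stiffened form $Q^1$ on $H_k$ is $\C u$. By
  Lemma~\ref{lem:index}, $\ind(L^1,k+t\xi)\ge1$ for small $t\neq0$. Hence
  $B^1_\xi(u)\le0$ by \eqref{eq:Bindex}. Now apply
  Lemma~\ref{lem:stiff}(ii) with $\sigma=1$ and $\sigma'=0$.
\end{proof}

\begin{lemma}
  \label{lem:half}
  Suppose that $k$ is a half-period, $\ind(L,k)=0$, and $u=f+ig\in H_k$ is
  a stationary wave. Then there are points $k'$ arbitrarily close to $k$
  with $\ind(L,k')\ge2$.
\end{lemma}

\begin{proof}
  Assume that $\ind(L,k')\le1$ near $k$. Both $f$ and $g$ lie in $H_k$; let
  $\cX$ be their real span. The product of two elements of $H_k$ is
  periodic.

  \emph{Step 1: reduction to an indefinite form.}
  The assumption is inherited by all $L^\sigma$. For $\sigma>0$ and
  $\xi\ne0$, the form $B^\sigma_\xi$ is real in the basis $f,g$, because
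  correctors of real functions can be taken purely imaginary. By
  \eqref{eq:Bindex} it is not negative definite, and by
  Lemma~\ref{lem:index} it is not positive definite. By
  Lemma~\ref{lem:stiff}(ii), $B^{1/2}_\xi<B^1_\xi<B^2_\xi$ on non-zero
  vectors. So $B^1_\xi$ takes both signs. Replacing $L$ by $L^1$, we may
  assume that the real solutions in $H_k$ form the space $\cX$, and that
  \begin{equation}
    \label{eq:indef}
    \det B_\xi<0\qquad\text{for all }\xi\neq0 .
  \end{equation}

  \emph{Step 2: solutions of linear growth.}
  On pairs $M=(m,n)\in\R^2\times\R^2$ consider the symmetric form
  \[
    \langle M,M'\rangle=Rm\cdot n'+Rm'\cdot n ,
    \qquad \langle M,M\rangle=2\det(m,n).
  \]
  It has signature $(2,2)$. Its null vectors are the pairs
  $\varphi\otimes\xi=(\varphi_1\xi,\varphi_2\xi)$, where
  $\varphi=\varphi_1f+\varphi_2g\in\cX$. Each plane $\cX\otimes\xi$ with
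  $\xi\ne0$ is its own orthogonal complement.

  By \eqref{eq:corrector}, for each $M$ there is a real solution
  \[
    z=(m\cdot x)f+(n\cdot x)g+v,\qquad v\in H_k,
  \]
  unique modulo $\cX$. We say that $z$ has \emph{growth} $M$. Put
  $\Phi=fm+gn$ and
  \[
    F_1=\int A(f\Phi+f\nabla v-v\nabla f),\qquad
    F_2=\int A(g\Phi+g\nabla v-v\nabla g),
  \]
  and define a linear map of $\R^4$ by $TM=(-RF_2,RF_1)$. Let primes refer to
  a second pair $M'$. The equation $Lz'=0$ says that
  \[
    Q(v',h)+\int\big(A\Phi'\cdot\nabla h
    -h(Am'\cdot\nabla f+An'\cdot\nabla g)\big)=0
  \]
  for all real $h\in H_k$. Taking $h=v$, we find
  \[
    \langle TM,M'\rangle=m'\cdot F_1+n'\cdot F_2
    =\int A\Phi\cdot\Phi'-Q(v,v').
  \]
  Hence $T$ is symmetric with respect to $\langle\cdot,\cdot\rangle$, and
  \begin{equation}
    \label{eq:BT}
    B_\xi(\varphi)=\langle TN,N\rangle,\qquad N=\varphi\otimes\xi .
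  \end{equation}

  Next we compute the transform of $z$. We have
  \begin{align*}
    \omega(f,z)&=\phantom{-}(n\cdot x)\nabla s+RA(f\Phi+f\nabla v-v\nabla f),\\
    \omega(g,z)&=-(m\cdot x)\nabla s+RA(g\Phi+g\nabla v-v\nabla g).
  \end{align*}
  Since $\int s=c$, it follows that, up to periodic functions,
  \[
    \alpha=(n\cdot x)s+(RF_1-cn)\cdot x,\qquad
    \beta=-(m\cdot x)s+(RF_2+cm)\cdot x .
  \]
  Substitution into \eqref{eq:W} shows that
  \begin{equation}
    \label{eq:growth}
    \text{the transform of a solution of growth $M$ has growth $(c-T)M$.}
  \end{equation}

  \emph{Step 3: the transformed forms.}
  Let $c\in\cC$ not be an eigenvalue of $T$, and let $h\in H_k$ be a real
  solution for $L_c$. Its primitives $\alpha,\beta$ are linear up to periodic
  functions. So its transform is a solution $z$ for $L$ of some growth $M$,
  and the transform of $z$ is $-h$. By \eqref{eq:growth}, $(c-T)M=0$. Thus
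  $M=0$ and $z\in\cX$. Formula \eqref{eq:W} maps $\cX$ into $\cX$, whence
  $h\in\cX$.

  It follows that $\ind(L_c,k)$ can change only at eigenvalues of $T$. This
  index is zero at $c=\infty$ and, by Lemma~\ref{lem:index}(ii), positive
  near both ends of the arc. Therefore $T$ has eigenvalues in both
  components of $\cC$. Let $c_+\in\cC$ and $c_-\in\cC$ be its largest and
  smallest real eigenvalues, and put
  \[
    I=(c_+,\infty)\cup\{\infty\}\cup(-\infty,c_-).
  \]
  For finite $c\in I$ we have $\ind(L_c,k)=0$, and the real solutions in
  $H_k$ form $\cX$. So Step~2 applies to $L_c$, and yields a map $T_c$ and
  forms $B_{c,\xi}$. Transforming twice changes the sign of a solution. By
  \eqref{eq:growth} this means that $(\tilde c-T_c)(c-T)=-1$, where
  $\tilde c=\int(-1/s)$. Since $\langle N,N\rangle=0$, formula \eqref{eq:BT}
  for $L_c$ becomes
  \begin{equation}
    \label{eq:Bc}
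    B_{c,\xi}(\varphi)=\big\langle(c-T)^{-1}N,N\big\rangle,
    \qquad N=\varphi\otimes\xi .
  \end{equation}
  In particular, $c^2B_{c,\xi}\to B_\xi$ as $|c|\to\infty$.

  By Lemma~\ref{lem:index}, $\ind(L_c,k')=1$ for $k'\ne k$ near $k$. So
  $B_{c,\xi}$ is not definite, by \eqref{eq:Bindex}. It is also not zero.
  Otherwise $(c-T)^{-1}$ would map $\cX\otimes\xi$ into its orthogonal
  complement, that is, into itself. Then $T$ would do the same, and $B_\xi$
  would vanish. Consequently the matrix $(B_{ab})$ of $B_{c,\xi}$ in the basis
  $f,g$ is never a multiple of the identity, and the winding number $\nu$ of
  \[
    \xi\mapsto B_{11}-B_{22}+2iB_{12},\qquad |\xi|=1,
  \]
  is well defined. By continuity and \eqref{eq:indef}, it is constant on $I$.

  \emph{Step 4: the two ends of $I$.}
  Let $\cK_\pm=\ker(c_\pm-T)$. If a null vector $\varphi\otimes\xi\neq0$
  belonged to $\cK_\pm$, then $\varphi$ would lie in the kernel of $B_\xi$,
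  contrary to \eqref{eq:indef}. So $\langle\cdot,\cdot\rangle$ is definite on
  $\cK_\pm$, and $\R^4=\cK_\pm\oplus\cK_\pm^\perp$ is a $T$-invariant
  splitting. If $\Pi_\pm$ is the projection onto the first summand, then
  \eqref{eq:Bc} gives
  \begin{equation}
    \label{eq:pole}
    B_{c,\xi}(\varphi)
    =\frac{\langle\Pi_\pm N,\Pi_\pm N\rangle}{c-c_\pm}+O(1),
    \qquad c\to c_\pm,\ c\in I .
  \end{equation}
  On the other hand, $B_{c,\xi}(\varphi)$ is a minimum over $v$, and so is at
  most $\int s^{-2}(A\xi\cdot\xi)\varphi^2$. This bound stays finite as
  $c\to c_\pm$. The null vectors span $\R^4$, so
  $\langle\cdot,\cdot\rangle$ must be negative on $\cK_+$ and positive on
  $\cK_-$.

  If $\dim\cK_\pm=2$, then $\cK_\pm^\perp$ is definite too, and
  $\Pi_\pm N\ne0$ for every null vector $N\neq0$. By \eqref{eq:pole},
  $B_{c,\xi}$ would become negative definite, which Step~3 excludes. So
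  $\cK_\pm$ is spanned by a single pair $(m_\pm,n_\pm)$. We have
  $\langle\varphi\otimes\xi,(m_\pm,n_\pm)\rangle
  =\ell_1\varphi_1+\ell_2\varphi_2$, where
  \[
    (\ell_1,\ell_2)=(R\xi\cdot n_\pm,\,-R\xi\cdot m_\pm)
  \]
  is a linear function of $\xi$ with determinant $\det(m_\pm,n_\pm)$. By
  \eqref{eq:pole}, the function $|c-c_\pm|(B_{11}-B_{22}+2iB_{12})$ converges
  uniformly on the circle to a negative multiple of $(\ell_1+i\ell_2)^2$.
  Its winding number is therefore $2\operatorname{sign}\det(m_\pm,n_\pm)$.
  Thus $\nu=-2$ near $c_+$ and $\nu=2$ near $c_-$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  At a touching point, $\lambda_1$ attains its maximum and $\lambda_2$ its
  minimum. So the first statement follows from Theorem~\ref{thm:main}.

  Under the additional assumptions there are $r$ pairs of touching points,
  with $r=0$ or $r=1$, and they are non-degenerate cones. We recall the
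  standard count of their parity. Away from the touching points, the
  eigenfunctions of $\lambda_1$ with $\overline{v(-x)}=v(x)$ form a real line
  bundle. Complex conjugation acts on this bundle and covers $k\mapsto-k$.
  At a half-period it acts as multiplication by the parity. The bundle
  therefore descends to the quotient of the Brillouin torus by
  $k\mapsto-k$, which is a sphere, with $4+r$ points removed. Its holonomy
  around a half-period is the parity. Its holonomy around a non-degenerate
  cone is $-1$, since the Berry phase is $\pi$. The product of all
  holonomies on a sphere is $1$, so the product of the parities is $(-1)^r$.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Deformed graphene}

For a honeycomb array of sufficiently deep wells, the first two bands touch
at the corners $\pm K$ of the Brillouin zone and do not overlap \cite{FLW}.
These cones are known to survive small even perturbations \cite{FW,BC}.
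Corollary~\ref{cor:main} removes the smallness. Consider any continuous path
of even media that starts at such a potential and along which the first two
bands do not overlap. The parities are constant as long as $\lambda_1$ stays
simple at the half-periods. Until then there are exactly two touching
points, and both are non-degenerate cones. They cannot flatten, split or meet
a third band, and no new pair can appear. They can disappear only through a
touching of type \eqref{eq:semi} at a half-period, as in \eqref{eq:model}.

\subsection{Overlapping bands}

For $H=-\Delta$ on the hexagonal lattice, the lowest eigenvalue at $K$ is
triple. The three branches have gradients $2K_1$, $2K_2$, $2K_3$, which make
angles of $2\pi/3$ with each other. In the direction of $K_1$ two of the
branches decrease. So $\lambda_2$ has no local minimum at $K$, and this
hypothesis cannot be dropped from Theorem~\ref{thm:main}.

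\subsection{Higher gaps}

Take the honeycomb potential above and regard it as periodic with respect to
the sublattice of index three on which $e^{iK\cdot\gamma}=1$. The third and
fourth bands now touch without overlapping at $k=0$, where the multiplicity
is four. So the theorem does not extend to all gaps.

\subsection{Non-planar hopping}
\label{sec:nonplanar}

Let $d_1,d_2,d_3$ be the nearest neighbor vectors of the honeycomb, and
replace $h$ in \eqref{eq:model} by
\[
  h(k)=-\sum_{l} e^{ik\cdot d_l}-p\sum_{l} e^{-2ik\cdot d_l},\qquad p>0 .
\]
This adds hopping across each hexagon \cite{BS}. The bands $\pm|h|$ do not
overlap, and all hoppings have the sign that a discrete Laplacian has. But
$h(K)=0$ and $\nabla h(K)$ is proportional to $1-2p$. At $p=\frac12$ the
touching at $K$ is degenerate, although $K$ is not a half-period. The new
edges cross each other. By Theorem~\ref{thm:main}, no operator \eqref{eq:H}
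has such a touching between its first two bands.

\begin{thebibliography}{99}

\bibitem{Ale} G.~Alessandrini, Strong unique continuation for general
elliptic equations in 2D, \emph{J. Math. Anal. Appl.} 386 (2012), 669--676.

\bibitem{BS} C.~Bena and L.~Simon, Dirac point metamorphosis from
third-neighbor couplings in graphene and related materials, \emph{Phys.
Rev. B} 83 (2011), 115404.

\bibitem{BC} G.~Berkolaiko and A.~Comech, Symmetry and Dirac points in
graphene spectrum, \emph{J. Spectr. Theory} 8 (2018), 1099--1147.

\bibitem{BP} G.~Berkolaiko and A.~Parulekar, Locating conical degeneracies
in the spectra of parametric self-adjoint matrices, arXiv:2001.02753.

\bibitem{CdV} Y.~Colin de Verdi\`ere, Sur les singularit\'es de van Hove
g\'en\'eriques, \emph{M\'em. Soc. Math. France} 46 (1991), 99--110.

\bibitem{DP} L.~Dieci and A.~Pugliese, Two-parameter SVD: coalescing
singular values and periodicity, \emph{SIAM J. Matrix Anal. Appl.} 31
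(2009), 375--403.

\bibitem{FLW} C.~L. Fefferman, J.~P. Lee-Thorp and M.~I. Weinstein,
Honeycomb Schr\"odinger operators in the strong binding regime, \emph{Comm.
Pure Appl. Math.} 71 (2018), 1178--1270.

\bibitem{FW} C.~L. Fefferman and M.~I. Weinstein, Honeycomb lattice
potentials and Dirac points, \emph{J. Amer. Math. Soc.} 25 (2012),
1169--1220.

\bibitem{FK} N.~Filonov and I.~Kachkovskiy, On the structure of band edges
of 2-dimensional periodic elliptic operators, \emph{Acta Math.} 221 (2018),
59--80.

\bibitem{FuK} L.~Fu and C.~L. Kane, Topological insulators with inversion
symmetry, \emph{Phys. Rev. B} 76 (2007), 045302.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial
Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GrT} P.~G. Grinevich and I.~A. Taimanov, Infinitesimal Darboux
transformations of the spectral curves of tori in the four-space,
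\emph{Int. Math. Res. Not.} (2007), rnm005.

\bibitem{Gru} V.~V. Grushin, Multiparameter perturbation theory of Fredholm
operators applied to Bloch functions, \emph{Math. Notes} 86 (2009),
767--774.

\bibitem{HJ} R.~A. Horn and C.~R. Johnson, \emph{Topics in Matrix
Analysis}, Cambridge University Press, 1991.

\bibitem{HLL} Y.~Huang, B.~Li and P.~Liu, Dirac points in high-contrast
dielectric honeycomb structures, arXiv:2610.19426.

\bibitem{Kato} T.~Kato, \emph{Perturbation Theory for Linear Operators},
2nd ed., Springer, 1976.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, Dimers and amoebae,
\emph{Ann. of Math.} 163 (2006), 1019--1056.

\bibitem{KWKR} Y.~Kim, B.~J. Wieder, C.~L. Kane and A.~M. Rappe, Dirac line
nodes in inversion-symmetric crystals, \emph{Phys. Rev. Lett.} 115 (2015),
036806.

\bibitem{Mon} G.~Montambaux, F.~Pi\'echon, J.-N. Fuchs and M.~O. Goerbig,
Merging of Dirac points in a two-dimensional crystal, \emph{Phys. Rev. B}
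80 (2009), 153412.

\bibitem{vNW} J.~von Neumann and E.~Wigner, \"Uber das Verhalten von
Eigenwerten bei adiabatischen Prozessen, \emph{Phys. Z.} 30 (1929),
467--470.

\bibitem{TT} I.~A. Taimanov and S.~P. Tsarev, On the Moutard transformation
and its applications to spectral theory and soliton equations, \emph{J.
Math. Sci.} 170 (2010), 371--387.

\bibitem{TY} Z.~Tao and M.~Yang, Band edges of periodic Schr\"odinger
operators are generically isolated and nondegenerate, arXiv:2608.30189.

\bibitem{Tar} L.~Tarruell, D.~Greif, T.~Uehlinger, G.~Jotzu and
T.~Esslinger, Creating, moving and merging Dirac points with a Fermi gas in
a tunable honeycomb lattice, \emph{Nature} 483 (2012), 302--305.

\end{thebibliography}

\end{document}
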